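\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\bb}{\mathbf B}
\newcommand{\bx}{\mathbf x}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\cx}{\mathcal X}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
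\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Mixing for fractional flows]{Exponential mixing for incompressible flows\\ driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study volume preserving flows on a compact manifold driven by a fractional Brownian motion with Hurst parameter $1/4<H<1$. Under a bracket condition on the two-point motion alone, we show that the top Lyapunov exponent is positive, that passive scalars are almost surely mixed at an exponential rate uniformly in the diffusivity $\ka$, and that they are dissipated in a time of order $|\log\ka|$. The proof combines a Norris type lemma on the space of vector fields with a spectral gap which holds conditionally on part of the noise.
\end{abstract}

\subjclass[2020]{60L20, 60G22, 37H15, 37A25, 76F25}
\keywords{fractional Brownian motion, rough paths, Norris lemma, Lyapunov exponents, mixing, enhanced dissipation}

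\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $m\ge2$ and volume one. Let $V_0,\dots,V_d$ be smooth divergence free vector fields on $M$, and let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(1/4,1)$. We consider the flow of the rough differential equation
\begin{equation}\label{eq:flow}
d\vp_t(x)=V_0(\vp_t(x))\,dt+\sum_{i=1}^dV_i(\vp_t(x))\,dB^i_t,\qquad \vp_0(x)=x,
\end{equation}
together with a passive scalar of diffusivity $\ka\ge0$ carried by this flow:
\begin{equation}\label{eq:scalar}
d\theta_t+V_0\cdot\nabla\theta_t\,dt+\sum_{i=1}^dV_i\cdot\nabla\theta_t\,dB^i_t=\ka\Delta\theta_t\,dt .
\end{equation}
We ask whether nearby particles separate exponentially fast, and whether $\theta_t$ is mixed exponentially fast for almost every realization of $B$.

\smallskip

For $H=1/2$ these questions are well understood. Positivity of the top Lyapunov exponent follows from nonlinear versions of Furstenberg's theorem \cite{Ba,Ca}. Dolgopyat, Kaloshin and Koralov \cite{DKK} proved almost sure exponential mixing, assuming H\"ormander's condition both for the two-point motion and for the motion on the unit tangent bundle. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2,BBP3} obtained chaos, mixing and enhanced dissipation for velocity fields solving stochastic fluid equations. Their program has been carried out for white transport noise in \cite{GY} and for independent compositions of maps in \cite{BCG,CIS}; see also \cite{DD}. All these works study the two-point motion through a Markov semigroup.

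\smallskip

When $H\neq1/2$ there is no such semigroup on the two-point space, and the noise has correlations which decay only polynomially. The motion of one particle has been studied in depth: it has smooth densities \cite{CHLT,HP,HT}, and an ergodic theory is available for it \cite{DPT,Ha,HP}. Results on several particles concern other regimes, such as synchronization \cite{BG}, or the expected value of the scalar \cite{FR}. To our knowledge, positivity of the Lyapunov exponent and almost sure exponential mixing for \eqref{eq:flow} have remained open for every $H\ne1/2$.

\smallskip

We prove both under a single bracket condition. Let $\cl$ be the linear span of the vector fields
\begin{equation}\label{eq:brackets}
[V_{j_1},[V_{j_2},\dots[V_{j_k},V_i]\dots]],\qquad 1\le i\le d,\quad 0\le j_1,\dots,j_k\le d,
\end{equation}
where $k\ge0$ if $H\ge1/2$, and $k\ge1$ if $H<1/2$. In the first case $\cl$ is the ideal generated by $V_1,\dots,V_d$ in ${\rm Lie}(V_0,\dots,V_d)$, as in the usual parabolic H\"ormander condition. In the second case it is the derived algebra of ${\rm Lie}(V_0,\dots,V_d)$.

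\begin{hypothesis}\label{hyp}
For all $x\neq y$ in $M$, we have $\{(X(x),X(y));\,X\in\cl\}=T_xM\times T_yM$.
\end{hypothesis}

Write $W^s$ for the Sobolev space of mean zero functions (or distributions) on $M$, with norm $\|f\|_s=\|(-\Delta)^{s/2}f\|_{L^2}$.

\begin{theorem}\label{thm:main}
Let $H\in(1/4,1)$ and assume Hypothesis \ref{hyp}. There exist deterministic constants $\lambda,\gamma>0$ and random variables $D_\ka$, $\ka\in[0,1]$, satisfying
\[
\lim_{u\to\infty}\ \sup_{\ka\in[0,1]}\bp(D_\ka>u)=0,
\]
such that the following statements hold.

\noindent\emph{(i)} For $\bp\otimes\vol$-almost every $(\omega,x)$, the limit $\lim_{t\to\infty}t^{-1}\log\|D\vp_t(x)\|$ exists and is at least $\lambda$.

\noindent\emph{(ii)} For each $\ka\in[0,1]$, almost surely, for all $t\ge0$ and $\theta_0\in W^1$,
\[
\|\theta_t\|_{-1}\le D_\ka\,e^{-\gamma t}\,\|\theta_0\|_1 .
\]
\noindent\emph{(iii)} For each $\ka\in(0,1]$, almost surely, for all $t\ge0$ and $\theta_0\in W^0$,
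\[
\|\theta_t\|_0\le D_\ka\,\ka^{-1}e^{-\gamma t}\,\|\theta_0\|_0 .
\]
\end{theorem}

The exponential rate in (ii) and the dissipation time $|\log\ka|$ given by (iii) are of optimal order (Remark \ref{rem:opt}). Four shear flows on the torus satisfy Hypothesis~\ref{hyp} for every $H$ (Example \ref{ex}). No assumption is made on the tangent motion, and we are not aware that this was known to be possible even for $H=1/2$. We prove tightness of the constants $D_\ka$, and make no claim about their moments.

\smallskip

The proof has three ingredients.

\smallskip

\noindent\emph{(i)} The first comes from Hu and Tindel \cite{HT}. They recover the integrand of a rough integral from a power variation, after freezing it on a coarse grid, and they iterate this Norris type lemma along Lie brackets in order to invert a Malliavin matrix. Related lemmas appear in \cite{CHLT,FS,HP}. We apply the mechanism to linear functionals on the space of all vector fields. It shows that the first order response of the \emph{whole diffeomorphism} $\vp_1$ to perturbations of a typical noise spans, after closure, a space containing $\cl$.

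\smallskip

\noindent\emph{(ii)} We split off from $B$ a sequence of independent and identically distributed perturbations, one in each unit time interval. Conditionally on the remainder, which carries all the memory, the flow is a composition of independent maps.

\smallskip

\noindent\emph{(iii)} Each conditionally averaged two-point operator is a strict contraction on the mean zero functions of $L^2(M\times M)$. The norm does not depend on the remainder, so these contractions can be multiplied however correlated they are. The use of $L^2$ gaps for products of random matrices goes back to Furstenberg \cite{Fu} and Virtser \cite{Vi}, and gaps for the two-point motion of independent identically distributed diffeomorphisms are studied in \cite{DD}. Our passage from almost invariant vectors to invariant measures on a projective space follows a classical pattern in rigidity theory \cite{Zi}. The deduction of almost sure mixing from two-point estimates is as in \cite{BBP2,DKK}.

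\smallskip

Section \ref{sec:prelim} collects what we need on rough flows and fBm, including the splitting. The Norris type lemma is the subject of Section \ref{sec:norris}. In Section \ref{sec:gap} we establish the spectral gap and deduce Theorem \ref{thm:main}.

\smallskip

\noindent\textbf{Notation:} The letter $C$ denotes a deterministic constant, independent of $\ka$, whose value may vary. We write $\delta f_{st}=f_t-f_s$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$. The set $M^{(2)}=\{(x,y);\,x\ne y\}$ is connected because $m\ge2$. For a diffeomorphism $\psi$ or a vector field $X$ on $M$, we denote by $\psi^{(2)},X^{(2)}$ the diagonal lifts to $M\times M$, and by $\hat\psi,\hat X$ the lifts to the projective tangent bundle $PM$.

\section{Rough flows and fractional Brownian motion}\label{sec:prelim}

\subsection{Rough flows}
Fix $\al$ with $\max(1/4,H/2)<\al<H$. Let $\cx$ be the closure of the lifts of smooth paths $[0,1]\to\R^d$ starting at $0$, for the $\al$-H\"older rough path metric. For $\bx\in\cx$ we write $\|\bx\|$ for its homogeneous norm, $x$ for the underlying path, and $\bx^w_{st}$ for the iterated integral indexed by a word $w$ in $\{1,\dots,d\}$.

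We use three standard facts, for which we refer to \cite[Chapters 9--12]{FV}. They apply on $M$ after embedding it in a Euclidean space and extending the fields with compact support.

\smallskip

\noindent\textbf{(F1)} Equation \eqref{eq:flow} driven by $\bx\in\cx$ generates smooth diffeomorphisms $\vp_t=\vp_t(\bx)$. They and their inverses depend continuously on $\bx$ in every $C^k$, uniformly in $t\in[0,1]$. In particular they preserve volume. Moreover
\[
K(\bx):=2+\sup_{t\le1}\big(\|\vp_t\|_{C^2}+\|\vp_t^{-1}\|_{C^2}\big)\quad\text{satisfies}\quad \log K(\bx)\le C(1+\|\bx\|^{1/\al}).
\]

\noindent\textbf{(F2)} The translation $T_h\bx$ of $\bx$ by a Lipschitz path $h$ is jointly continuous in $(h,\bx)$, and $T_hT_{h'}=T_{h+h'}$. For smooth $h_1,\dots,h_J$ and $a\cdot h=\sum_ja_jh_j$, the map $(a,y)\mapsto\psi_a(y):=\vp_1(\bx)^{-1}\circ\vp_1(T_{a\cdot h}\bx)(y)$ is smooth. Duhamel's formula gives $\partial_{a_j}\psi_a|_{a=0}=X_{h_j}$, where
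\begin{equation}\label{eq:response}
X_h:=\sum_{i=1}^d\int_0^1\vp_s^*V_i\;dh^i_s,\qquad \vp_s^*U:=(D\vp_s)^{-1}\,U\circ\vp_s .
\end{equation}

\noindent\textbf{(F3)} For a smooth vector field $U$ and $w=(w_1,\dots,w_k)$, set $U_w=[V_{w_1},\dots[V_{w_k},U]\dots]$. There is $\mu>1$ such that, in $C^1$ norm,
\begin{equation}\label{eq:euler}
\vp_t^*U-\vp_s^*U=\sum_{1\le|w|\le1/\al}\bx^w_{st}\,\vp_s^*U_w+(t-s)\,\vp_s^*[V_0,U]+O(|t-s|^\mu).
\end{equation}
This is the Euler estimate for the equation solved by the $2$-jet of $\vp_t$ at a point, since the $1$-jet of $\vp_t^*U$ is a smooth function of that $2$-jet. It is uniform over $M$.

\subsection{The advection-diffusion equation}
We define the solution of \eqref{eq:scalar} by the usual flow transformation: $\theta_t=G_t\circ\vp_t^{-1}$, where
\begin{equation}\label{eq:lag}
\partial_tG_t=\ka\dv(A_t\nabla G_t),\qquad G_0=\theta_0,\qquad A_t=(D\vp_t^{\,T}D\vp_t)^{-1}.
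\end{equation}
For smooth $x$ this is the classical solution. Write $\theta_t=S^\ka_t(\bx)\theta_0$. These operators are contractions of $L^2(M)$ which preserve constants and integrals. They are strongly continuous in $\bx$ by (F1), and they compose under concatenation of paths. We set
\[
\Sigma^\ka(\bx)=S^\ka_1(\bx)\otimes S^\ka_1(\bx),\qquad\text{acting on }L^2(M\times M).
\]
Thus $\Sigma^0(\bx)F=F\circ(\vp_1^{(2)})^{-1}$. The next lemma will let us treat all diffusivities at once.

\begin{lemma}\label{lem:diff}
With $K=K(\bx)$, for all $\ka\ge0$ and $F\in L^2(M\times M)$,
\[
\|\Sigma^\ka(\bx)F-\Sigma^0(\bx)F\|^2\le K^C\big(\|F\|^2-\|\Sigma^\ka(\bx)F\|^2\big).
\]
\end{lemma}

\begin{proof}
We have $\Sigma^\ka F=\Sigma^0G_1$, where $G$ solves \eqref{eq:lag} on $M\times M$ with coefficient $A_t\oplus A_t$ and $G_0=F$. The eigenvalues of this coefficient lie in $[K^{-C},K^C]$. Let $\eta=\|G_0\|^2-\|G_1\|^2$. The energy identity gives $\ka\int_0^1\|\nabla G_t\|^2dt\le K^C\eta$, so there is $s\in(0,1)$ with $\ka\|\nabla G_s\|^2\le K^C\eta$. Testing the equation against $G_s$ we get, for $\tau\in\{0,1\}$,
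\[
|\langle G_\tau-G_s,G_s\rangle|\le\ka K^C\|\nabla G_s\|\int_0^1\|\nabla G_t\|\,dt\le K^C\eta .
\]
Hence $\|G_\tau-G_s\|^2=\|G_\tau\|^2-\|G_s\|^2-2\langle G_\tau-G_s,G_s\rangle\le K^C\eta$. It follows that $\|G_1-G_0\|^2\le K^C\eta$, and we conclude because $\Sigma^0$ is an isometry.
\end{proof}

\begin{lemma}\label{lem:H1}
For $t\le1$ and $\ka\ge0$, the operator $S_t^\ka(\bx)$ has norm at most $K^C$ on $W^1$ and on $W^{-1}$. For $\ka>0$, the operator $S_1^\ka(\bx)$ has norm at most $\ka^{-1/2}K^C$ from $W^0$ to $W^1$ and from $W^{-1}$ to $W^0$.
\end{lemma}

\begin{proof}
Test \eqref{eq:lag} against $-\Delta G_t$ and integrate by parts. Since $A_t\ge K^{-C}$ and $\|A_t\|_{C^1}\le K^C$,
\[
\frac d{dt}\|\nabla G\|^2\le-\ka K^{-C}\|\nabla^2G\|^2+\ka K^C\|\nabla G\|\big(\|\nabla^2G\|+\|\nabla G\|\big)\le\ka K^C\|\nabla G\|^2 .
\]
The energy identity gives $\ka\int_s^1\|\nabla G_r\|^2dr\le K^C\|G_s\|^2$. With Poincar\'e's inequality, we obtain $\|G_t\|_1\le K^C\|G_s\|_1$ for $s\le t$. Choosing $s$ such that $\ka\|\nabla G_s\|^2\le K^C\|G_0\|^2$, we also get $\sqrt\ka\,\|G_1\|_1\le K^C\|G_0\|$.

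Composition with $\vp_t^{\pm1}$ has norm at most $K^C$ on $W^1$, which proves the two bounds involving $W^1$. The adjoint evolution of \eqref{eq:lag} has the same form with time reversed, so the other two follow by duality.
\end{proof}

\subsection{Fractional Brownian motion}
We take $B$ indexed by $\R$. For $k\in\Z$, the lifts of the dyadic piecewise linear approximations of $(B_{k+t}-B_k)_{t\in[0,1]}$ converge in probability to some $\bb_k\in\cx$, and $\|\bb_k\|$ has moments of all orders \cite[Chapter 15]{FV}. Equations \eqref{eq:flow} and \eqref{eq:scalar} are solved on $[k,k+1]$ with the driver $\bb_k$. The increments of $B$ are stationary and mixing under time shifts.

Fractional Gaussian noise has spectral density proportional to $|\zeta|^{1-2H}$. The Cameron--Martin space $\ch$ of $B$ therefore has the norm
\begin{equation}\label{eq:CM}
\|h\|_\ch^2=c_H\int_\R|\zeta|^{2H-1}\big|\widehat{h'}(\zeta)\big|^2d\zeta,\qquad h_0=0 .
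\end{equation}
We denote by $h\mapsto B(h)$ the isometry from $\ch$ to $L^2(\Omega)$ with $\be[B(h)B_t]=h_t$.

Let $L_l$ be the Legendre polynomial of degree $l$ on $[0,1]$, and $e_1,\dots,e_d$ the canonical basis of $\R^d$. Let $(h_j)_{j\ge1}$ enumerate the paths
\begin{equation}\label{eq:hj}
t\mapsto e_i\int_0^tL_l(s)\,ds,\qquad 1\le i\le d,\qquad l\ge0\ \text{ if }H\ge\tfrac12,\quad l\ge1\ \text{ if }H<\tfrac12 .
\end{equation}
For $H<1/2$ these paths vanish at $t=1$. This is needed because the weight in \eqref{eq:CM} is then singular at the origin, and it is the reason for the restriction $k\ge1$ in \eqref{eq:brackets}.

\begin{proposition}\label{prop:split}
There are numbers $\sigma_j>0$ with $\sum_j\sigma_j\|h_j\|_{C^1}<\infty$ and, on an extension of the probability space, independent standard Gaussian variables $(g_{k,j})_{k\in\Z,j\ge1}$ with the following property. Set
\[
\xi_k=\sum_j\sigma_jg_{k,j}h_j,\qquad \bb'_k=T_{-\xi_k}\bb_k .
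\]
Then $(\bb'_k)_{k\in\Z}$ is stationary, ergodic, and independent of $(g_{k,j})$.
\end{proposition}

\begin{proof}
Let $f_j=h_j'\mathbf 1_{[0,1]}$, and let $h_{k,j}\in\ch$ be the path with derivative $f_j(\cdot-k)$. We have $|\hat f_j(\zeta)|\le C_j/(1+|\zeta|)$, and also $\hat f_j(0)=0$ if $H<1/2$. Hence
\[
\sup_\zeta\sum_{l\in\Z}|\zeta+2\pi l|^{2H-1}|\hat f_j(\zeta+2\pi l)|^2<\infty .
\]
By \eqref{eq:CM} and Parseval's identity, $\|\sum_kc_kh_{k,j}\|_\ch\le C'_j\|c\|_{\ell^2(\Z)}$. Choose $\sigma_j>0$ such that $\sum_j(\sigma_jC_j')^2\le1$ and $\sum_j\sigma_j\|h_j\|_{C^1}<\infty$. If $(\ep_{k,j})$ is the canonical basis of $\ell^2=\ell^2(\Z\times\N)$, then $\Lambda\ep_{k,j}=\sigma_jh_{k,j}$ defines a contraction $\Lambda:\ell^2\to\ch$.

Let $g'$ be an isonormal Gaussian process on $\ell^2$ independent of $B$, and put
\[
g_{k,j}=B(\Lambda\ep_{k,j})+g'\big((1-\Lambda^*\Lambda)^{1/2}\ep_{k,j}\big).
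\]
These variables are orthonormal, hence independent. The series defining $\xi_k$ converges almost surely in $C^1$. For $t\in[0,1]$,
\[
\be[(B_{k+t}-B_k)\,g_{l,j}]=\sigma_jh_j(t)\mathbf 1_{k=l}=\be[\xi_k(t)\,g_{l,j}].
\]
So the Gaussian family $B'_k(t)=B_{k+t}-B_k-\xi_k(t)$ is independent of $(g_{l,j})$. By (F2), $\bb'_k$ is the limit in probability of the lifts of the piecewise linear approximations of $B'_k$, and thus it is a function of $B'_k$.

Finally, the construction commutes with integer shifts. The sequence $(\bb'_k)$ is therefore a factor of the product of two mixing systems, namely the increments of $B$ and the process $g'$.
\end{proof}

\section{A Norris type lemma for vector fields}\label{sec:norris}

The argument of \cite[Section 3]{HT} uses a fourth order variation and gives quantitative bounds. We need only a qualitative statement, for which the quadratic variation is enough. For a function $f_{st}$ of two times and a dyadic interval $I\subset[0,1]$, set $t_k=k2^{-n}$ and
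\[
\mathcal V_n(f;I)=\Big(2^{n(2H-1)}\sum_{[t_k,t_{k+1}]\subset I}|f_{t_kt_{k+1}}|^2\Big)^{1/2}.
\]
This is a seminorm in $f$, and it tends to $0$ if $f_{st}=O(|t-s|^\beta)$ with $\beta>H$.

\begin{definition}
We call $\bx\in\cx$ \emph{typical} if $\mathcal V_n(v\cdot\delta x;I)^2\to|v|^2|I|$ as $n\to\infty$, for all $v\in\R^d$ and all dyadic intervals $I$.
\end{definition}

\begin{lemma}\label{lem:typical}
Almost surely $\bb_0$ is typical. If $\bx$ is typical and $h$ is Lipschitz, then $T_h\bx$ is typical.
\end{lemma}

\begin{proof}
Let $|v|=1$. By scaling, $\mathcal V_n(v\cdot\delta B;I)^2$ has the law of $2^{-n}$ times a sum of $2^n|I|$ squares of a stationary standard Gaussian sequence, whose correlations are $\rho(k)=O(|k|^{2H-2})$. Its mean is $|I|$, and its variance is at most $2^{1-n}\sum_{|k|\le2^n}\rho(k)^2$, which decays geometrically in $n$. The Borel--Cantelli lemma and polarization give the first claim. The second holds because $\mathcal V_n(\delta h;I)\to0$.
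\end{proof}

\begin{lemma}\label{lem:norris}
Let $\bx$ be typical. Suppose that $\delta z_{st}=\zeta_s\cdot\delta x_{st}+O(|t-s|^\beta)$, where $\beta>H$ and $\zeta:[0,1]\to\R^d$ is continuous. Then $\mathcal V_n(\delta z;[0,1])\to\|\zeta\|_{L^2[0,1]}$. In particular $\zeta=0$ if $z$ is constant.
\end{lemma}

\begin{proof}
Freeze $\zeta$ on a coarse dyadic grid, so as to get a step function $\bar\zeta$ with $\sup|\zeta-\bar\zeta|\le\ep$. Since $\bx$ is typical, $\mathcal V_n(\bar\zeta\cdot\delta x;[0,1])\to\|\bar\zeta\|_{L^2}$ and $\mathcal V_n(\delta x;[0,1])\to\sqrt d$. Therefore $\limsup_n\mathcal V_n(\delta z-\bar\zeta\cdot\delta x;[0,1])\le\ep\sqrt d$. Let $\ep\to0$.
\end{proof}

We now iterate this lemma along brackets. The exceptional set in Lemma \ref{lem:typical} involves the noise alone, so the functional $\ell$ below may depend on $\bx$ in an arbitrary way. This will be essential in Section \ref{sec:gap}.

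\begin{proposition}\label{prop:norris}
Let $\bx$ be typical, and let $\ell$ be a linear functional on smooth vector fields which is continuous for the $C^1$ norm. If $\ell(X_{h_j})=0$ for all $j$, with $X_{h_j}$ given by \eqref{eq:response} and \eqref{eq:hj}, then $\ell$ vanishes on $\cl$.
\end{proposition}

\begin{proof}
For a smooth vector field $U$, set $Z^U_t=\ell(\vp_t^*U)$.

\step{Step 1: If $Z^U$ is constant, then $Z^{[V_j,U]}\equiv0$ for $0\le j\le d$.}
By \eqref{eq:euler},
\[
\delta Z^U_{st}=\sum_{i=1}^dZ_s^{[V_i,U]}\,\delta x^i_{st}+O\big(|t-s|^{\min(2\al,1)}\big),
\]
and $\min(2\al,1)>H$. Lemma \ref{lem:norris} gives $Z^{[V_i,U]}\equiv0$ for $1\le i\le d$. Repeating the argument, we get $Z^{U_w}\equiv0$ for every nonempty word $w$ in $\{1,\dots,d\}$. Relation \eqref{eq:euler} now reads $0=(t-s)Z_s^{[V_0,U]}+O(|t-s|^\mu)$ with $\mu>1$. Hence $Z^{[V_0,U]}\equiv0$.

\step{Step 2: Iteration.}
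Our assumption says that the continuous function $Z^{V_i}$ is orthogonal to all the polynomials $L_l$ allowed in \eqref{eq:hj}. So it is zero if $H\ge1/2$, and constant if $H<1/2$. By Step 1 and induction, $Z^U\equiv0$ for every field $U$ in \eqref{eq:brackets}. At $t=0$ this gives $\ell(U)=0$.
\end{proof}

\section{A spectral gap for the two-point motion}\label{sec:gap}

Hypothesis \ref{hyp} is assumed throughout this section. The two-point motion degenerates near the diagonal, where it is governed by the action on $PM$. We first show that the hypothesis controls this action as well.

\subsection{Invariant measures on the projective bundle}
We shall use Furstenberg's lemma \cite[Section 3.2]{Zi}: if a probability measure on the projective space $PE$ of a finite dimensional space $E$ charges no proper projective subspace, then its stabilizer in ${\rm PGL}(E)$ is compact. We also use the Chow--Rashevskii theorem \cite[Chapter 2]{Mo}: on a connected manifold, the Carnot--Carath\'eodory distance of a bracket generating distribution is finite and induces the manifold topology.

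\begin{proposition}\label{prop:noinv}
No probability measure on $PM$ is invariant under the flows of all the fields $\hat X$, $X\in\cl$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the group generated by the flows of the elements of $\cl$. Its orbits in $M$ and in $M^{(2)}$ are open by Hypothesis \ref{hyp}, so it acts transitively on both spaces. Given a point of $M$, choose $X_1,\dots,X_m\in\cl$ forming a basis there, and set $g_s=e^{s_1X_1}\circ\dots\circ e^{s_mX_m}$. For $x$ near that point, the maps $s\mapsto g_sx$ are charts of uniform size. Suppose now that $\nu$ is a $\Gamma$-invariant probability measure on $PM$.

\step{Step 1: Disintegration.}
The projection of $\nu$ to $M$ is annihilated by divergence free fields which span $TM$, so it equals $\vol$. Write $\nu=\int\nu_x\,dx$. For each $g\in\Gamma$ we have $\nu_{gx}=\hat g_*\nu_x$ for almost every $x$. By Fubini's theorem, for almost every $x$ we have $\nu_{g_sx}=(\hat g_s)_*\nu_x$ for almost every $s$. Thus $x\mapsto\nu_x$ has a weakly continuous version, first in charts and then on $M$. For this version, $\nu_{gx}=\hat g_*\nu_x$ for all $g$ and all $x$.

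\step{Step 2: An invariant distribution with a conformal structure.}
Fix $x_0$, and let $E_0\subset T_{x_0}M$ be a subspace of minimal dimension such that $\nu_{x_0}(PE_0)>0$. Two distinct subspaces of that dimension intersect in a $\nu_{x_0}$-null set, so only finitely many have the same mass as $E_0$. The orbit $\tilde M$ of $(x_0,E_0)$ in the Grassmann bundle therefore has finite fibres over $M$. The maps $g_s$ trivialize it locally, so $\tilde M$ is a finite smooth covering of $M$. It is compact, and it is connected because $\Gamma$ is generated by flows.

The group $\Gamma$ acts transitively on $\tilde M$. It preserves the lifted volume and the tautological distribution $\ce\subset T\tilde M$, whose value at $(x,E)$ is $E$. By minimality and Furstenberg's lemma, the stabilizer of $(x_0,E_0)$ preserves an inner product on $E_0$ up to scalars. Transporting it by $\Gamma$ gives an invariant conformal structure on $\ce$, which is smooth since it is locally transported by the $g_s$.

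Let $\ce^j$ be spanned by the brackets of length at most $j$ of sections of $\ce$. These distributions are invariant, hence of constant rank. Their union $\ce^\infty$ is involutive and has positive rank.

\step{Step 3: The case $\ce^\infty\ne T\tilde M$.}
By the Frobenius theorem there are local coordinates $(u,w)$ in which $\ce^\infty$ is spanned by the $u$-directions. Every $X\in\cl$ preserves $\ce^\infty$, so its $w$-component does not depend on $u$. Hypothesis \ref{hyp} then fails at two nearby points having the same $w$-coordinate.

\step{Step 4: The case $\ce^\infty=T\tilde M$.}
We use Popp's construction \cite[Chapter 10]{Mo}. Iterated brackets define surjective bundle maps $\ce^{\otimes j}\to\ce^j/\ce^{j-1}$. An inner product on $\ce$ thus induces inner products on these quotients, and hence a volume density on $\tilde M$. Multiplying lengths in $\ce$ by $c$ multiplies this density by $c^Q$, where $Q=\sum_jj\,{\rm rank}(\ce^j/\ce^{j-1})>0$. So exactly one metric in our conformal class induces the lifted volume. By uniqueness, this metric is $\Gamma$-invariant.

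For $x,y\in M$, let $\varrho(x,y)$ be the smallest Carnot--Carath\'eodory distance between a lift of $x$ and a lift of $y$. This function is $\Gamma$-invariant and positive on $M^{(2)}$, and it tends to $0$ as $y\to x$. This contradicts transitivity on $M^{(2)}$.
\end{proof}

\subsection{The averaged two-point operator}
Let $\pi$ be the law of $\xi_0$ in Proposition \ref{prop:split}, and let $L^2_0$ be the space of mean zero functions in $L^2(M\times M)$. Define
\[
P^\ka(\bx)F=\int\Sigma^\ka(T_\xi\bx)F\;\pi(d\xi),\qquad r(\bx)=\sup_{\ka\ge0}\|P^\ka(\bx)\|_{L^2_0\to L_0^2}\le1 .
\]
The function $r$ is measurable, as a supremum of the continuous functions $\bx\mapsto\|P^\ka(\bx)F\|$.

\begin{theorem}\label{thm:gap}
If $\bx$ is typical, then $r(\bx)<1$.
\end{theorem}

\begin{proof}
Otherwise there are $\ka_n\ge0$ and unit vectors $F_n\in L^2_0$ such that $\bar F_n:=P^{\ka_n}(\bx)F_n$ satisfies $\|\bar F_n\|\to1$. We pass to subsequences without changing notation.

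\step{Step 1: Almost invariance.}
Since the operators $\Sigma^\ka$ are contractions,
\[
\int\|\Sigma^{\ka_n}(T_\xi\bx)F_n-\bar F_n\|^2\,\pi(d\xi)\le1-\|\bar F_n\|^2\to0 .
\]
Along a subsequence, the integrand tends to $0$ for all $\xi$ in a set $A$ with $\pi(A)=1$. For $\xi\in A$ we then have $\|\Sigma^{\ka_n}(T_\xi\bx)F_n\|\to1$, and Lemma \ref{lem:diff} yields
\begin{equation}\label{eq:A}
\|\Sigma^0(T_\xi\bx)F_n-\bar F_n\|\to0,\qquad\xi\in A .
\end{equation}
The measure $\pi$ is quasi-invariant under translation by finite combinations of the $h_j$. By Fubini's theorem we can therefore fix $\xi\in A$ such that, for every $J$, we have $\xi+a\cdot h\in A$ for Lebesgue almost every $a\in\R^J$.

The rough path $T_\xi\bx$ is typical by Lemma \ref{lem:typical}. From now on $\psi_a$ and $X_{h_j}$ are the objects of (F2) associated with $T_\xi\bx$. Comparing \eqref{eq:A} at $\xi$ and at $\xi+a\cdot h$, and using that all the maps preserve volume, we get
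\begin{equation}\label{eq:ai}
\|F_n\circ\psi_a^{(2)}-F_n\|\to0\qquad\text{for every $J$ and almost every }a\in\R^J .
\end{equation}

\step{Step 2: No mass remains away from the diagonal.}
Let $z=(x,y)\in M^{(2)}$. Apply Proposition \ref{prop:norris} to the functionals $\ell(X)=\eta\cdot X(x)+\eta'\cdot X(y)$. Together with Hypothesis \ref{hyp}, it shows that the vectors $X^{(2)}_{h_j}(z)$, $j\ge1$, span the tangent space at $z$.

We may assume that $F_n$ converges weakly to some $F\in L^2_0$. By \eqref{eq:ai}, $F\circ\psi^{(2)}_a=F$ for almost every $a$, and then for all $a$ by continuity. Differentiating at $a=0$ gives $X_{h_j}^{(2)}F=0$ in the sense of distributions, for all $j$. Thus $F$ is constant on the connected set $M^{(2)}$, and so $F=0$.

For $z$ as above, choose $J$ such that $a\mapsto\psi^{(2)}_a(z)$ is a submersion at $0\in\R^J$. Let $\chi$ be a smooth probability density on $\R^J$ with small support around $0$, and set
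\[
\mathcal Kf=\int\chi(a)\,f\circ\psi_a^{(2)}\,da .
\]
For $z'$ in a small neighbourhood $O$ of $z$, the image of $\chi(a)da$ under $a\mapsto\psi_a^{(2)}(z')$ has a density which is bounded uniformly in $z'$. Hence $\mathcal K$ is Hilbert--Schmidt from $L^2(M\times M)$ to $L^2(O)$, and $\mathcal KF_n\to0$ in $L^2(O)$. Moreover $\|\mathcal KF_n-F_n\|\to0$, by \eqref{eq:ai} and dominated convergence. We conclude that $F_n\to0$ in $L^2_{\rm loc}(M^{(2)})$. In other words, the probability measures $\mu_n=|F_n|^2dx\,dy$ concentrate on the diagonal.

\step{Step 3: Blowing up the diagonal.}
For $f\in C(PM)$, set $f^\sharp(x,y)=f(x,[\exp_x^{-1}y])$ if ${\rm dist}(x,y)$ is positive and less than the injectivity radius, and $f^\sharp=0$ otherwise. By Step 2 and compactness of $PM$, there is a probability measure $\nu$ on $PM$ such that, along a subsequence,
\[
\int f^\sharp\,d\mu_n\to\int f\,d\nu,\qquad f\in C(PM).
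\]
For a smooth diffeomorphism $\psi$, the difference $f^\sharp\circ\psi^{(2)}-(f\circ\hat\psi)^\sharp$ tends to $0$ uniformly as ${\rm dist}(x,y)\to0$. If $\psi$ preserves volume, we also have
\[
\Big|\int(f^\sharp\circ\psi^{(2)}-f^\sharp)\,d\mu_n\Big|\le2\sup|f|\;\|F_n\circ\psi^{(2)}-F_n\| .
\]
By \eqref{eq:ai}, it follows that $\int f\circ\hat\psi_a\,d\nu=\int f\,d\nu$ for almost every $a$, and then for all $a$.

\step{Step 4: Conclusion.}
For $f\in C^\infty(PM)$, the functional $\ell(X)=\int\hat Xf\,d\nu$ is continuous for the $C^1$ norm. Differentiating the identity of Step 3 at $a=0$ gives $\ell(X_{h_j})=0$ for all $j$. By Proposition \ref{prop:norris}, $\ell$ vanishes on $\cl$. As $f$ is arbitrary, $\nu$ is invariant under the flow of $\hat X$ for each $X\in\cl$. This contradicts Proposition \ref{prop:noinv}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $S^\ka_{s,t}$ be the solution operator of \eqref{eq:scalar} from time $s$ to time $t$, and set $K_n=K(\bb_n)$. By (F1), the variables $\log K_n$ are identically distributed and integrable. Hence, almost surely,
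\begin{equation}\label{eq:Kn}
n^{-1}\log K_n\to0 .
\end{equation}

\step{Step 1: Conditional decay of the two-point operator.}
Let $\cg$ be the $\sigma$-field generated by $(\bb'_k)_{k\in\Z}$. We have $\bb_k=T_{\xi_k}\bb'_k$, and given $\cg$ the $\xi_k$ are independent with law $\pi$. Therefore
\[
\be\big[(S^\ka_{0,n}\otimes S^\ka_{0,n})F\,\big|\,\cg\big]=P^\ka(\bb'_{n-1})\cdots P^\ka(\bb'_0)F .
\]
By Lemma \ref{lem:typical} and Theorem \ref{thm:gap}, $r(\bb'_0)<1$ almost surely. Birkhoff's theorem provides a deterministic $b>0$ and a finite $\cg$-measurable variable $\Xi$ such that $\prod_{k<n}r(\bb_k')\le\Xi e^{-2bn}$ for all $n$. Consequently, for all $\ka\ge0$ and $F,F'\in L^2(M\times M)$,
\begin{equation}\label{eq:key}
\Big|\be\big[\langle(S^\ka_{0,n}\otimes S^\ka_{0,n})F,F'\rangle\,\big|\,\cg\big]-\int F\int F'\Big|\le\Xi\,e^{-2bn}\|F\|\,\|F'\| .
\end{equation}

\step{Step 2: The Lyapunov exponent.}
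The limit in (i) exists by Kingman's theorem, applied to the skew product which preserves $\bp\otimes\vol$, and by \eqref{eq:Kn}. Fix $n$ and $R\ge1$. Apply \eqref{eq:key} with $\ka=0$, taking for $F$ and $F'$ the indicator functions of $\{{\rm dist}\le\ep\}$ and $\{{\rm dist}\le R\ep\}$. This gives
\begin{multline*}
\be\big[\vol^{\otimes2}\{(x,y);\ {\rm dist}(x,y)\le\ep,\ {\rm dist}(\vp_nx,\vp_ny)\le R\ep\}\,\big|\,\cg\big]\\
\le C\,\Xi e^{-2bn}R^{m/2}\ep^m+CR^m\ep^{2m}.
\end{multline*}
If $\|D\vp_n(x)\|<R$, then for small $\ep$ the first inequality defining this set implies the second. Divide by $\ep^m$ and let $\ep\to0$ along a sequence. Fatou's lemma yields
\[
\be\big[\vol\{x;\ \|D\vp_n(x)\|<R\}\,\big|\,\cg\big]\le C\,\Xi e^{-2bn}R^{m/2}.
\]
With $R=e^{\lambda n}$ and $\lambda=2b/m$, the right hand side is summable in $n$. The Borel--Cantelli lemma proves (i).

\step{Step 3: Mixing.}
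Let $(u_j)_{j\ge1}$ be an orthonormal basis of $W^0$ with $-\Delta u_j=\lambda_ju_j$. Weyl's law gives $\sum_j\lambda_j^{-m}<\infty$. The squared Hilbert--Schmidt norm of $S^\ka_{0,n}:W^m\to W^{-m}$ is
\[
Q_n=\sum_{i,j}(\lambda_i\lambda_j)^{-m}\langle S^\ka_{0,n}u_i,u_j\rangle^2 .
\]
Taking $F=u_i\otimes u_i$ and $F'=u_j\otimes u_j$ in \eqref{eq:key}, we get $\be[Q_n|\cg]\le C\,\Xi e^{-2bn}$. Thus $Y_\ka=\sum_ne^{bn}Q_n$ satisfies $\be[Y_\ka|\cg]\le C\,\Xi$, and
\[
\sup_\ka\bp(Y_\ka>u)\le\be[\min(1,C\,\Xi/u)]\to0\qquad(u\to\infty).
\]
Since $S^\ka_{0,n}$ is a contraction of $W^0$, interpolation bounds its norm from $W^1$ to $W^{-1}$ by $Q_n^{1/(2m)}$. Lemma \ref{lem:H1} then gives, for $t\in[n,n+1]$,
\[
\|S^\ka_{0,t}\|_{W^1\to W^{-1}}\le K_n^C\,(Y_\ka e^{-bn})^{1/(2m)} .
\]
In view of \eqref{eq:Kn}, statement (ii) follows for any $\gamma<b/(2m)$, with a tight family of constants.

\step{Step 4: Enhanced dissipation.}
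For $n\ge1$, write $S^\ka_{0,n+1}=S^\ka_{n,n+1}S^\ka_{1,n}S^\ka_{0,1}$. By stationarity, the operators $S^\ka_{1,n}$ obey (ii) with a constant $\tilde D_\ka$ having the same law as the one found in Step 3. The smoothing bounds of Lemma \ref{lem:H1} give
\[
\|S^\ka_{0,n+1}\|_{W^0\to W^0}\le\ka^{-1}(K_0K_n)^C\,\tilde D_\ka\,e^{-\gamma(n-1)} .
\]
The norm $\|\theta_t\|_0$ is nonincreasing in $t$. Using \eqref{eq:Kn} once more, we obtain (iii) after decreasing $\gamma$ and enlarging $D_\ka$. The enlarged family is still tight. \qed

\begin{remark}\label{rem:opt}
Lemma \ref{lem:H1} and the ergodic theorem give $\|\theta_t\|_1\le\Xi'e^{Ct}\|\theta_0\|_1$, where $\Xi'$ is almost surely finite and independent of $\ka$. For $\ka=0$ we have $\|\theta_0\|_0^2=\|\theta_t\|_0^2\le\|\theta_t\|_1\|\theta_t\|_{-1}$, so the decay in (ii) cannot be faster than exponential. For $\ka>0$ we have $\|\theta_0\|_0^2-\|\theta_t\|_0^2=2\ka\int_0^t\|\theta_s\|_1^2ds$. Halving the $L^2$ norm of a fixed nonzero $\theta_0\in W^1$ therefore takes a time at least $c|\log\ka|$ as $\ka\to0$, for some $c>0$.
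\end{remark}

\begin{example}\label{ex}
On $M=(\R/2\pi\Z)^2$, let $V_0$ be any smooth divergence free field, and take
\[
V_1=(\sin x_2,0),\quad V_2=(\cos x_2,0),\quad V_3=(0,\sin x_1),\quad V_4=(0,\cos x_1).
\]
The complex span of $V_1,\dots,V_4$ consists of the Hamiltonian fields of the combinations of $e^{\pm ix_1}$ and $e^{\pm ix_2}$. The Poisson bracket of $e^{ik\cdot x}$ and $e^{il\cdot x}$ is $\pm(k_1l_2-k_2l_1)e^{i(k+l)\cdot x}$. Bracketing with the generators thus moves a frequency $k$ to $k\pm(1,0)$ when $k_2\ne0$, and to $k\pm(0,1)$ when $k_1\neq0$. Every nonzero frequency is reached from a generator by a nonempty sequence of such moves. So $\cl$ contains the Hamiltonian field of every trigonometric polynomial. The gradient of such a polynomial can be prescribed at two distinct points, and hence Theorem \ref{thm:main} applies for every $H\in(1/4,1)$.
\end{example}

\end{document}
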